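\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\allowdisplaybreaks
\numberwithin{equation}{subsection}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\F}{\mathbb{F}_q}
\newcommand{\hh}{\hat{h}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Mo}{Mo}
\DeclareMathOperator{\Diff}{Diff}

\begin{document}

\title[Linear relations on Drinfeld modules]{Sharp uniform bounds for linear relations on Drinfeld modules}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11G09; Secondary 11G50, 11R58}

\begin{abstract}
Let $E$ be a Drinfeld $\F[t]$-module of rank $r$ over a finite extension $L$ of $\F(\theta)$. We prove that the linear relations among finitely many points of $E(L)$, spanning a module of rank $\rho$, have a basis whose degrees add up to at most
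\[
\tfrac{\rho}{r}\log_q(\hh/H_E)+(\rho+r)(\delta_L+14)+\log_q(1+\delta_L).
\]
Here $\hh$ is the joint canonical height of the points, $H_E$ is one plus the height of $E$, and $\delta_L$ is the logarithmic root discriminant of $L$. The coefficients $\rho/r$ and $\rho+r$ are best possible for all $q,r,\rho$. We also prove a bound in which $L$ enters only through the logarithm of its degree. These are analogues of a theorem of Masser with no unspecified dependence on $E$ or $L$, and they improve a theorem of Y.-T.~Chen.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Motivation}
Consider finitely many rational points on an elliptic curve over a number field. How large must the generators of their group of relations be? Masser gave the following estimate.

\begin{theorem}[{\cite[Thm.~E]{Mas88}}]
Let $E$ be an elliptic curve over a number field $K$. Let $\omega$ be the order of $E(K)_{\mathrm{tor}}$ and $\eta_1$ the least positive N\'eron--Tate height on $E(K)$. The relations among $\ell$ points of $E(K)$ of height at most $\eta_2\geq\eta_1$ are generated by vectors whose entries have absolute value at most $\ell^{\ell-1}\omega(\eta_2/\eta_1)^{(\ell-1)/2}$.
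\end{theorem}

The curve and the field enter through $\omega$ and $\eta_1$, which are hard to control. In this paper we prove an analogue for Drinfeld modules in which no such quantities remain, and we show that its leading terms are optimal.

\subsection{The main result}
Let $q$ be a power of a prime $p$. \emph{All logarithms are to the base $q$.} Let $L$ be an extension of $k=\F(\theta)$ of finite degree $n$. For a place $v$ of $L$ put $|x|_v:=q^{-\deg(v)\ord_v(x)/n}$, where degrees are taken over $\F$. If $L_s/k$ is the maximal separable subextension of $L/k$, we set
\[
\delta_L:=\deg\Diff(L_s/k)/[L_s:k].
\]
Let $E=(\mathbb{G}_{a/L},\phi)$ be the Drinfeld $\F[t]$-module of rank $r$ given by $\phi_t=\theta+\kappa_1\tau+\cdots+\kappa_r\tau^r\in L[\tau]$, where $\tau(x)=x^q$ and $\kappa_r\ne0$. Its height is
\[
h_E:=\sum_v\max_{1\leq j\leq r}\frac{\log|\kappa_j|_v}{q^j-1}\geq0,\qquad\text{and we put } H_E:=1+h_E.
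\]
The local canonical heights, and the joint canonical height of a finite set $S\subset E(L)$, are
\[
\hh_v(x):=\lim_{j\to\infty}q^{-rj}\log^+|\phi_{t^j}(x)|_v,\qquad \hh(S):=\sum_v\max_{x\in S}\hh_v(x).
\]
For one point this is the canonical height of Denis \cite{Den92b}. In general $\hh(S)\leq\sum_{x\in S}\hh(x)$.

Given $P_1,\dots,P_\ell\in E(L)$, let $\rho$ be the rank of the $\F[t]$-module which they span, let $\hh:=\hh(\{P_1,\dots,P_\ell\})$, and let
\[
G:=\Big\{(a_1,\dots,a_\ell)\in\F[t]^\ell\ \Big|\ \sum_i\phi_{a_i}(P_i)=0\Big\}.
\]
The degree of a vector is the largest degree of its entries. We write $\deg G$ for the minimum of $\sum_i\deg_t\mathbf{m}_i$ over all bases $\mathbf{m}_1,\dots,\mathbf{m}_{\ell-\rho}$ of $G$.

An analogue of Masser's theorem was first obtained by Denis \cite[Appendix~2]{Den92a} by means of canonical heights. Chen \cite{Che20} proved that $G$ is generated by vectors of degree less than $d+\ell$, where $d=\dim_{\F}\mathcal{L}(D)$ for an explicit divisor $D$ recalled in Remark~\ref{Rmk:Chen}, and asked whether this is optimal. For fixed $E$ and $L$, this bound grows linearly with $\hh$. An algorithm computing $G$ for arbitrary $t$-modules is given in \cite{CHN26}.

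The geometry of numbers gives logarithmic growth in $\hh$, but it brings in the analogues of $\omega$ and $\eta_1$. Ghioca \cite{Ghi07} and Ingram \cite{Ing14} bounded these in terms of the number of places of bad reduction. Bosser and Galateau \cite{BG19} gave a lower bound for $\eta_1$ which is polynomial in the degree and depends on $E$. Uniform results for abelian varieties over function fields of characteristic zero were recently proved in \cite{LY26,GG26}.

Our main theorem has no hypothesis on $E$ or $L$. Terms with a factor $\rho$ are read as zero when $\rho=0$.

\begin{theorem}\label{Thm:Main}
For all $L$, $E$ and $P_1,\dots,P_\ell$ as above,
\[
\deg G\leq\frac{\rho}{r}\log\frac{\hh}{H_E}+(\rho+r)(\delta_L+14)+\log(1+\delta_L).
\]
\end{theorem}

This bounds the sum of the degrees of a basis. Its leading terms cannot be improved even for the degree of a single generator.

\begin{theorem}\label{Thm:Optimal}
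Fix $q$, $r\geq1$ and $\rho\geq0$.
\begin{enumerate}
\item There are examples with $\ell=\rho+1$ and $\delta_L$ arbitrarily large in which the generator of $G$ has degree at least
\[
\frac{\rho}{r}\log\frac{\hh}{H_E}+(\rho+r)(\delta_L-5).
\]
If $\rho\geq1$, then $\hh$ can be taken arbitrarily large for each of these pairs $(E,L)$.
\item For $\rho=0$ there are examples with $\delta_L$ arbitrarily large and $\deg G\geq r(\delta_L-3)+\log(1+\delta_L)$.
\end{enumerate}
\end{theorem}

Fields of small degree can have large discriminant. The next theorem covers this situation.

\begin{theorem}\label{Thm:Degree}
Put $\iota=1$ if $L/k$ is separable, and $\iota=r+1$ otherwise. Then
\begin{align}
\deg G&\leq\frac{\rho}{r}\log\frac{\hh}{H_E}+\Big(2+\frac{\iota\rho}{r}\Big)(\log n+14r),\label{Eq:Deg1}\\
\deg G&\leq\frac{\rho}{r}\log\hh+\Big(1+\frac{\rho}{r}\Big)(\log n+11r)+\log(H_E+\log n).\label{Eq:Deg2}
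\end{align}
\end{theorem}

One consequence, Corollary~\ref{Cor:Height}, is a lower bound for the canonical height which is linear in $H_E$ and polynomial in $n$, with a constant depending only on $q$ and $r$.

\begin{remark}
Two points remain open. We do not know whether the term $\log(1+\delta_L)$ is needed when $\rho\geq1$. Also, we do not determine the best coefficient of $\log n$ in Theorem~\ref{Thm:Degree}. The examples of Section~4.2 show that it is at least $1$ already for $\rho=0$. In particular, we do not prove the Lehmer conjecture of Denis \cite{Den92b}.
\end{remark}

\subsection{Strategy and organization}
If $\deg G$ is large, then $E(L)$ contains an $\F$-subspace $W$ of large dimension and small joint height. We exclude such subspaces by means of two determinants.

The first is a Moore determinant of elements of $W$ with one extra row, which is a high Frobenius power of their derivatives. The product formula for this determinant forces the genus of $L$ to be large. The second is a function on the square of the curve of $L$ which vanishes to high order along the diagonal. Intersection theory then bounds the genus from above in terms of $n$.

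Several ingredients have precedents. Differentiating points over a function field goes back to Manin \cite{Man63}, and determinants mixing derivatives with Frobenius powers to St\"ohr and Voloch \cite{SV86}. Lemma~\ref{Lem:Local}(1) is a version of the local arguments of \cite{Ghi07,Ing14}. Multiplicities along the diagonal were used to bound gonality over $\mathbb{C}$ by Hwang and To, and by Bakker and Tsimerman; see \cite[\S6]{BT18}. The proof of \eqref{Eq:Deg2} adapts the pigeonhole argument at one infinite place from \cite{Mas89,HS99}.

Section~2 contains the local estimates. Theorems~\ref{Thm:Main} and~\ref{Thm:Degree} are proved in Section~3. Section~4 gives the application to heights and the proof of Theorem~\ref{Thm:Optimal}.

\section{Preliminaries}

\subsection{Table of Symbols}
For a place $v$ of $L$ we use the following notation.
\begin{itemize}
\setlength{\leftskip}{0.8cm}
\item[$\overline{L}_v$] := an algebraic closure of the completion $L_v$.
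\item[$c_v$] := $\log|\kappa_r|_v/(q^r-1)$, so that $\sum_vc_v=0$.
\item[$h_v$] := $\max_{1\leq j\leq r}\big(\log|\kappa_j|_v/(q^j-1)\big)-c_v\geq0$, so that $\sum_vh_v=h_E$.
\item[$\epsilon_v$] := $\log^+|\theta|_v$, so that $\sum_v\epsilon_v=1$.
\item[$s_v(x)$] := $\log|x|_v+c_v$ for $x\in\overline{L}_v$.
\end{itemize}
We put $\kappa_0:=\theta$. A \emph{subspace} of a field always means a finite-dimensional $\F$-subspace.

\subsection{Local heights}
We use the following facts from \cite{Den92b,Poo95}. On $\overline{L}_v$ one has
\[
\hh_v(x+y)\leq\max\{\hh_v(x),\hh_v(y)\},\qquad \hh_v(\phi_a(x))=q^{r\deg a}\hh_v(x)\quad(a\neq0).
\]
A point of $E(L)$ has height zero exactly when it is torsion, and $E(L)_{\mathrm{tor}}$ is finite. The numbers $h_E$ and $\hh(S)$ do not change under finite extension of $L$.

The quantities $\hh_v$, $h_v$ and $s_v$ are invariant under isomorphisms over $\overline{L}_v$. In local statements about them we may therefore assume $|\kappa_r|_v=1$.

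\begin{lemma}\label{Lem:Escape}
For $x\in\overline{L}_v$ we have $s_v(x)\leq\hh_v(x)+h_v+\epsilon_v$.
\end{lemma}

\begin{proof}
Assume $|\kappa_r|_v=1$ and $\log|x|_v>h_v+\epsilon_v$. For $0\leq j<r$ we have $q^j-1\leq q^r-q^j$, and hence $\log|\kappa_j|_v<(q^r-q^j)\log|x|_v$. Thus $|\phi_t(x)|_v=|x|_v^{q^r}$. Iterating gives $\hh_v(x)=\log|x|_v$.
\end{proof}

\subsection{Moore determinants}
Put $\Mo(w_1,\dots,w_i):=\det(w_a^{q^j})_{0\leq j<i,\,1\leq a\leq i}$. This is an alternating $\F$-multilinear function. Up to sign it is the product of all $w_a+w$, where $1\leq a\leq i$ and $w$ runs over the $\F$-linear combinations of $w_{a+1},\dots,w_i$ \cite[\S1.3]{Gos96}.

Let $W\subset\overline{L}_v$ be a subspace. Lifting bases of the graded pieces of the filtration by $|\cdot|_v$ gives an \emph{orthogonal basis} $w_1,w_2,\dots$ of $W$. This means that $|w_1|_v\geq|w_2|_v\geq\cdots$, and that $|\sum b_aw_a|_v=\max_{b_a\neq0}|w_a|_v$ for $b_a\in\F$ not all zero. For $a,i\leq\dim W$ define
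\[
s_{a,v}(W):=s_v(w_a),\qquad M_{i,v}(W):=\sum_{a=1}^iq^{i-a}s_{a,v}(W).
\]
We have $s_{a,v}(W)\leq\lambda$ if and only if $\{w\in W\mid s_v(w)\leq\lambda\}$ has codimension less than $a$. So $s_{a,v}(W)$ is independent of the basis and does not decrease when $W$ is enlarged.

For $a_1<\dots<a_i$, the product expression for $\Mo$ gives
\begin{equation}\label{Eq:Moore}
|\Mo(w_{a_1},\dots,w_{a_i})|_v=\prod_{j=1}^i|w_{a_j}|_v^{q^{i-j}}.
\end{equation}
By multilinearity it follows that
\begin{equation}\label{Eq:MooreMax}
M_{i,v}(W)=\max_{u_1,\dots,u_i\in W}\log|\Mo(u_1,\dots,u_i)|_v+\frac{q^i-1}{q-1}c_v.
\end{equation}
For $W\subset L$ we put $M_i(W):=\sum_vM_{i,v}(W)$. The product formula gives $M_i(W)\geq0$.

\begin{lemma}\label{Lem:Local}
Let $W\subset\overline{L}_v$ be a subspace and $\beta:=\max_{w\in W}\hh_v(w)$.
\begin{enumerate}
\item If $J\geq2$ and $\dim W>rJ$, then $s_{rJ+1,v}(W)\leq q^{rJ}\beta-h_v/2-(J-3)\epsilon_v$.
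\item If $1\leq i\leq\dim W$, then $M_{i,v}(W)\leq q^i\beta+h_v+(i+2)\epsilon_v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume $|\kappa_r|_v=1$.

(1) Put $\lambda(x):=\log|x|_v+h_v$. By the Newton polygon, a smallest root $x$ of $\phi_t(X)=y$ satisfies $|\kappa_jx^{q^j}|_v\leq|y|_v$ for all $j$. Using an index $j\geq1$ which realizes $h_v$, and then $j=0$, we get
\[
\lambda(x)\leq\tfrac12\max\{\lambda(y),0\},\qquad\lambda(x)\leq\lambda(y)-\log|\theta|_v.
\]
Let $w\in W$ and $y_0:=\phi_{t^J}(w)$. By Lemma~\ref{Lem:Escape}, $\lambda(y_0)\leq\Lambda:=q^{rJ}\beta+2h_v+\epsilon_v$. Let $y_{j+1}$ be a smallest root of $\phi_t(X)=y_j$. Then $\lambda(y_2)\leq\Lambda/4$. For the remaining steps use the first inequality if $\epsilon_v=0$ and the second if $\epsilon_v>0$. This gives $\lambda(y_J)\leq\Lambda/4-(J-2)\epsilon_v$.

Hence $y_J$ lies in the ball $B$ about $0$ whose logarithmic radius is the right side of (1). Since $w-y_J\in E[t^J]$, we have $W\subset B+E[t^J]$. Therefore $W\cap B$ has codimension at most $rJ$ in $W$.

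(2) Choose $f\in\{t,t+1\}$ with $\log|f(\theta)|_v=\epsilon_v$. If $x\neq0$ and $\log|x|_v<-h_v$, then $\log|\phi_f(x)|_v=\log|x|_v+\epsilon_v$. So every non-zero $x\in E[f^a]$ has $\log|x|_v\geq-h_v-a\epsilon_v$.

For $I>i$ put $W':=W+E[f^I]$. Since $\dim E[f^a]\geq a$, we have $s_{a,v}(W')\geq-h_v-a\epsilon_v$ for $a\leq I$. Thus
\begin{align*}
q^{i-I}M_{I,v}(W')&\geq M_{i,v}(W)-\sum_{a>i}q^{i-a}(h_v+a\epsilon_v)\\
&\geq M_{i,v}(W)-h_v-(i+2)\epsilon_v.
\end{align*}
In a Moore matrix, replace each row $(u^{q^{rb+c}})$, where $0\leq c<r$, by $(\phi_{t^b}(u)^{q^c})$. This is a triangular transformation whose diagonal entries have absolute value $1$. As $\hh_v\leq\beta$ on $W'$, Lemma~\ref{Lem:Escape} and \eqref{Eq:MooreMax} give
\[
M_{I,v}(W')\leq q^I\beta+Iq^r(h_v+\epsilon_v).
\]
Combine the two estimates and let $I\to\infty$.
\end{proof}

\section{The main theorem}

\subsection{From relations to subspaces of small height}

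\begin{lemma}\label{Lem:Reduction}
For every $c\in\mathbb{Z}$ there is a subspace $W\subset E(L)$ with $\dim W\geq\deg G-\rho c$ such that, for all $v$,
\[
\max_{w\in W}\hh_v(w)\leq q^{-r(c+1)}\max_i\hh_v(P_i).
\]
\end{lemma}

\begin{proof}
Choose a basis $(\mathbf{m}_i)$ of $G$ realizing $\deg G$. Its vectors of leading coefficients are linearly independent, since otherwise one of the degrees could be lowered. Hence $\deg_t\sum b_i\mathbf{m}_i=\max_i(\deg b_i+\deg_t\mathbf{m}_i)$.

Let $V_j$ be the $\F$-span of the $\phi_{t^a}(P_i)$ with $0\leq a\leq j$. For large $j$ we get
\begin{equation}\label{Eq:Hilbert}
\dim V_j=\ell(j+1)-\sum_i(j+1-\deg_t\mathbf{m}_i)=\rho(j+1)+\deg G.
\end{equation}
Fix such a $j$ with $j+1+c\geq0$, and put
\[
W_b:=\{x\in L\mid\phi_{t^a}(x)\in V_j\text{ for }0\leq a\leq b\}.
\]
Then $W_0=V_j$, and $W_{b+1}$ is the kernel of $\phi_{t^{b+1}}:W_b\to V_{j+1}/V_j$. The target has dimension $\rho$, so $\dim W_b\geq\dim V_j-\rho b$. On $W_b$ we have $\hh_v\leq q^{r(j-b)}\max_i\hh_v(P_i)$. Take $W:=W_{j+1+c}$.
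\end{proof}

\begin{remark}\label{Rmk:Chen}
Chen's divisor is the least divisor $D=\sum D_v\cdot v$ such that all $P_i$ lie in $\mathcal{L}(D)$ and the radii $S_v:=q^{D_v\deg(v)/n}$ satisfy
\[
|\kappa_r|_vS_v^{q^r}\geq\max\{S_v,\,|\kappa_j|_vS_v^{q^j}\}\qquad(0\leq j<r).
\]
Iterating $\phi_t$ shows that $|x|_v\leq S_v$ if and only if $\hh_v(x)\leq\log S_v+c_v$. Hence $\hh\leq\deg(D)/n$, so all our bounds are logarithmic in $\deg D$. Moreover, for $c=-1$ the subspace of Lemma~\ref{Lem:Reduction} lies in $\mathcal{L}(D)$. This gives $\deg G\leq d-\rho$, which contains Chen's bound.
\end{remark}

\subsection{A Moore determinant with a differentiated row}
Call a subspace $W\subset L$ \emph{normalized} if $1\in W$ and $L=\F(W+\phi_t(W))$.

Any $W$ with $\dim W>r$ can be normalized. First replace $E$ by an isomorphic module so that $1\in W$. The values of $\phi_t$ on $r+1$ independent elements of $W$ determine $\kappa_0,\dots,\kappa_r$ through an invertible Moore matrix. So the field $\F(W+\phi_t(W))$ contains $k$ and all $\kappa_j$, and we may replace $L$ by it. These changes preserve $H_E$ and $\hh(W)$, and do not increase $n$, $\delta_L$ or $\iota$.

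Write $\theta=z^{p^a}$ with $z\in L\setminus L^p$, and put $x':=dx/dz$ for $x\in L$. The $p^a$-th power map identifies $L/\F(z)$ with $L_s/k$. Hence
\begin{equation}\label{Eq:gamma}
\gamma:=\deg\operatorname{div}(dz)/n=(\delta_L-2)/p^a\leq\delta_L.
\end{equation}
With $\dot\phi_t:=\sum_{j=0}^r\kappa_j'\tau^j$ we have
\begin{equation}\label{Eq:Derivative}
\phi_t(x)'=\theta x'+\dot\phi_t(x).
\end{equation}

\begin{lemma}\label{Lem:Zero1}
Let $W$ be normalized, $0\leq m<i$ and $\dim W\geq i+r$. Then the $i+1$ maps $w\mapsto w^{q^j}$ $(0\leq j<i)$ and $w\mapsto(w')^{q^m}$ on $W+\phi_t(W)$ are linearly independent over $L$.
\end{lemma}

\begin{proof}
The first $i$ maps are independent. Suppose that $(w')^{q^m}=A(w)$ on $W+\phi_t(W)$, where $A\in L[\tau]$ and $\deg A<i$. By \eqref{Eq:Derivative}, the two sides of
\[
A\phi_t-\theta^{q^m}A=\tau^m\dot\phi_t
\]
agree on $W$. They have degree less than $i+r$, so they are equal in $L[\tau]$.

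Comparing degrees gives $\deg A\leq m$. If the lowest term of $A$ were $c\tau^j$ with $j<m$, the left side would contain the non-zero term $c(\theta^{q^j}-\theta^{q^m})\tau^j$, which is impossible. Thus $A=c\tau^m$, and taking $w=1$ gives $c=0$. So the derivation vanishes on a set of generators of $L$, a contradiction.
\end{proof}

\begin{proposition}\label{Prop:Lower}
Let $W$ be normalized and let $J\geq2$ be an integer. If $\dim W\geq r(J+1)+\log(rJ)+4$, then
\[
\gamma\geq J-4+h_E/4-q^{r(J+1)+2}\,\hh(W).
\]
\end{proposition}

\begin{proof}
Put $m:=\lceil\log(rJ)\rceil+2$, $b:=rJ+1$ and $i:=b+m$. Then $\dim W\geq i+r$. Since $m\leq rJ+1$, we also have $q^m\geq4rJ\geq i+2$.

By Lemma~\ref{Lem:Zero1} there is a subspace $U\subset W+\phi_t(W)$ with basis $u_1,\dots,u_{i+1}$ such that
\[
\mathcal{D}:=\det\big(u_a,\ u_a^q,\ \dots,\ u_a^{q^{i-1}},\ (u_a')^{q^m}\big)_{1\leq a\leq i+1}\neq0.
\]
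A change of basis multiplies $\mathcal{D}$ by an element of $\F^\times$. To estimate $|\mathcal{D}|_v$ we may therefore take the basis orthogonal at $v$.

Put $f:=u_b$. Since $m<i$, replacing each $u_a'$ by $f\cdot(u_a/f)'=u_a'-(f'/f)u_a$ does not change $\mathcal{D}$. Let $\varpi_v\in L$ be a uniformizer at $v$. For $x\in L$ we have $|dx/d\varpi_v|_v\leq\max\{1,|x|_v^2\}$. Let $N_a$ be the absolute value of the Moore determinant of the basis with $u_a$ omitted. Expanding along the differentiated entries gives
\[
|\mathcal{D}|_v\leq|\varpi_v'f|_v^{q^m}\max_a\Big(N_a\max\{1,|u_a/f|_v\}^{2q^m}\Big).
\]
By \eqref{Eq:Moore},
\[
N_a/N_{i+1}=\prod_{j=a}^i|u_{j+1}/u_j|_v^{q^{i-j}}\leq1.
\]
For $a\geq b$ we have $|u_a/f|_v\leq1$. For $a<b$, the factors with $j<b$ have exponent at least $q^{m+1}\geq2q^m$, so $N_a/N_{i+1}\leq|f/u_a|_v^{2q^m}$. Consequently
\[
|\mathcal{D}|_v\leq|\varpi_v'u_b|_v^{q^m}N_{i+1}.
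\]

Now $\sum_v\log|\varpi_v'|_v=\gamma$ and $\sum_vc_v=0$. The product formula and Lemma~\ref{Lem:Local} give
\begin{align*}
0&\leq\gamma+\sum_vs_{b,v}(U)+q^{-m}M_i(U)\\
&\leq\gamma-h_E/2-(J-3)+(q+1)q^{rJ}\hh(U)+q^{-m}(h_E+i+2).
\end{align*}
The last term is at most $h_E/4+1$, and $\hh(U)\leq q^r\hh(W)$. The proposition follows.
\end{proof}

\subsection{A determinant on the square of the curve}
This subsection is needed only for \eqref{Eq:Deg1}. Let $i\geq1$, and let $W$ be normalized with $\dim W\geq2i+r$. Put
\begin{equation}\label{Eq:V}
V:=\sum_{j=0}^b\phi_{t^j}(W),\qquad b:=\begin{cases}1&\text{if $L/k$ is separable,}\\ i&\text{otherwise.}\end{cases}
\end{equation}

\begin{lemma}\label{Lem:Zero2}
Let $K\supset L$ be algebraically closed, and let $\sigma:L\to K$ be an $\F(z)$-embedding other than the inclusion. Define $x,y,\dot y:V\to K$ by $x(w)=w$, $y(w)=\sigma(w)$ and $\dot y(w)=\sigma(w')$. Suppose that the $2i$ maps $x^{q^j},y^{q^j}$ $(0\leq j<i)$ are linearly dependent over $K$, and let $N$ be their span.

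Then there are $f,g\in K[\tau]$ with $f(x)=g(y)$ and $1\leq e:=\max\{\deg f,\deg g\}<i$ such that:
\begin{enumerate}
\item $\dim_KN=i+e$, and the constant term of $g$ is non-zero;
\item the maps $\dot y^{q^j}$ $(0\leq j<i-e)$ are linearly independent modulo $N$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\mathcal{K}$ be the division ring of fractions of $K[\tau]$. It embeds in both $K(\!(\tau)\!)$ and $K(\!(\tau^{-1})\!)$. A \emph{relation} on a subspace is a row over $K[\tau]$ which annihilates the column $(x,y)$, or $(x,y,\dot y)$, on that subspace. We need the following count.
\begin{quote}
$(*)$ Let $(a_{jl})$ be a square matrix whose rows $R_j$ are relations on $W$ and are left linearly independent over $\mathcal{K}$. If $\deg a_{jl}\leq\alpha_j+\beta_l$ with integers $\alpha_j,\beta_l$, then $\dim W\leq\sum\alpha_j+\sum\beta_l$.
\end{quote}
To see this, take $T$ large. The rows whose $l$-th entry has degree less than $T+\beta_l$ form a $K$-space of dimension $\sum(T+\beta_l)$. It maps onto $\operatorname{Hom}_{\F}(W,K)$, because $x$ is injective. The kernel contains the $\sum(T-\alpha_j)$ independent rows $\tau^aR_j$ with $0\leq a<T-\alpha_j$. This proves $(*)$.

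Put $\psi:=\sigma(\phi_t)$ and $\dot\psi:=\sigma(\dot\phi_t)$. By \eqref{Eq:Derivative}, if $R$ is a relation on $V$, then $R\Phi$ is a relation on $W$, where
\[
\Phi:=\begin{pmatrix}\phi_t&0&0\\0&\psi&0\\0&\dot\psi&\theta\end{pmatrix}.
\]

\emph{Proof of (1).} Choose a non-zero relation $(f,-g)$ on $V$ of least degree $e$. Then $e<i$. Both $f$ and $g$ are non-zero, since $\dim V\geq i$. If $e=0$, then $y=x$ because $1\in V$. This is impossible because $V$ generates $L$. So $e\geq1$.

By $(*)$, every relation between $x$ and $y$ on $W$ of degree less than $i+r$ has the form $c\,(f,-g)$ with $c\in\mathcal{K}$. For a non-zero relation on $V$ of degree less than $i$ we have $0\leq\deg c<i-e$. So these relations form a space of dimension at most $i-e$, and the $\tau^j(f,-g)$ with $0\leq j<i-e$ are a basis. Hence $\dim N=i+e$.

The relation $(f\phi_t,-g\psi)$ on $W$ is also a multiple of $(f,-g)$. Therefore $\xi:=f^{-1}g$ satisfies
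\begin{equation}\label{Eq:Isogeny}
\phi_t\xi=\xi\psi.
\end{equation}
If the lowest term of $\xi\in K(\!(\tau)\!)$ has exponent $j$, this gives $\theta=\theta^{q^j}$, so $j=0$. Thus the lowest terms of $f$ and $g$ have the same exponent. That exponent is zero, since otherwise we could cancel $\tau$ on the left and lower $e$.

\emph{Proof of (2).} Put $R_1:=(f,-g,0)$. Suppose that $R_2=(A_1,A_2,B)$ is a relation on $V$ with $\deg A_1,\deg A_2<i$, $B\neq0$ and $\deg B<i-e$. Apply $(*)$ to $R_1,R_2,R_2\Phi$ with
\[
(\alpha_j)=(e,\ i-1,\ i-1+r),\qquad(\beta_l)=(0,0,-e).
\]
The sum of the weights is $2i+r-2<\dim W$. As $R_1$ and $R_2$ are independent, $R_2\Phi$ lies in their left $\mathcal{K}$-span.

Put $\omega:=-B^{-1}(A_1\xi+A_2)$. The column $(\xi,1,\omega)$ is annihilated by $R_1$ and $R_2$, and hence by $R_2\Phi$. In view of \eqref{Eq:Isogeny}, this says
\begin{equation}\label{Eq:KS}
\omega\psi-\theta\omega=\dot\psi.
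\end{equation}

We claim that $\omega\in K$. Let $C_0$ generate the non-zero left ideal $\{C\in K[\tau]\mid C\omega\in K[\tau]\}$. By \eqref{Eq:KS} this ideal contains $C_0\theta$, so $C_0\theta\in KC_0$. The $\theta^{q^j}$ are distinct, so $C_0$ is a monomial. Hence $\omega$ is a Laurent polynomial in $\tau$. The highest term in \eqref{Eq:KS} excludes positive exponents in $\omega$, and the lowest term excludes negative ones. This proves the claim.

The constant term of \eqref{Eq:KS} now gives $\theta'=0$. If $L/k$ is separable, then $z=\theta$ and we have a contradiction.

Suppose that $L/k$ is inseparable. The coefficient of $\tau^r$ in \eqref{Eq:KS} gives $\omega=\sigma(\omega_0)$, where $\omega_0:=\kappa_r'/\kappa_r$. Put $\chi(w):=w'-\omega_0w$. By \eqref{Eq:Derivative} and \eqref{Eq:KS}, we have $\chi(\phi_t(w))=\theta\chi(w)$ on $L$. If $\chi(W)=0$, then $\omega_0=-\chi(1)=0$ and the derivation vanishes on $W+\phi_t(W)$, which is impossible. So $\chi(W)\neq0$, and \eqref{Eq:V} gives $\dim\chi(V)>i$.

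On the other hand, $K[\tau]/K[\tau]f$ has dimension at most $e$. So there are $C,C_1\in K[\tau]$ with $C\neq0$, $\deg C\leq e$ and $CA_1=C_1f$. The row $CR_2-C_1R_1$ has first entry zero and annihilates $(\xi,1,\omega)$. It therefore equals $CB\,(0,-\omega,1)$. Thus $CB$ vanishes on $\sigma(\chi(V))$. This is impossible, since $CB\neq0$ and $\deg CB<i$.
\end{proof}

\begin{proposition}\label{Prop:Upper}
With $W$ and $V$ as above, $q^{i-1}\gamma\leq2nM_i(V)$.
\end{proposition}

\begin{proof}
We may assume $\gamma>0$. Let $Y$ be the smooth projective curve over $\overline{\mathbb{F}}_q$ with function field $L\overline{\mathbb{F}}_q$, and let $\mathfrak{g}$ be its genus. The map $z:Y\to\mathbb{P}^1$ is separable, and its degree $n_0$ satisfies $1<n_0\leq n$.

Let $\mathcal{A}$ be the least divisor on $Y$ whose space of sections contains all Moore determinants of $i$ elements of $V$, and put $a:=\deg\mathcal{A}$. In passing from $L$ to $Y$, degrees of divisors are divided by the degree of the constant field of $L$ over $\F$. So \eqref{Eq:MooreMax} gives
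\begin{equation}\label{Eq:Ratio}
a/(2\mathfrak{g}-2)=M_i(V)/\gamma.
\end{equation}

Let $p_1,p_2:Y\times Y\to Y$ be the projections, with fibre classes $F_1,F_2$. For $\mathbf{u}=(u_1,\dots,u_{2i})\in V^{2i}$, let $\Theta_{\mathbf{u}}$ be the determinant with rows
\[
(p_1^*u_l^{q^j})_{1\leq l\leq2i},\qquad(p_2^*u_l^{q^j})_{1\leq l\leq2i}\qquad(0\leq j<i).
\]
By Laplace expansion, $\Theta_{\mathbf{u}}$ is a section of $p_1^*\mathcal{A}+p_2^*\mathcal{A}$. Subtracting corresponding rows shows that it vanishes along the diagonal $\Delta$ to order at least $1+q+\dots+q^{i-1}$.

The divisor $F:=Y\times_{\mathbb{P}^1}Y$ is reduced and numerically equivalent to $n_0(F_1+F_2)$. Write $F=\Delta+\sum Z$ as a sum of prime divisors.

\textbf{Claim.} For each $Z$, some $\Theta_{\mathbf{u}}$ has order at most $\sum_{0\leq j<i-1}q^j$ along $Z$.

The projections $Z\to Y$ are separable, and $\varepsilon:=p_2^*z-p_1^*z$ is a uniformizer along $Z$. The completed local ring is therefore $K_0[\![\varepsilon]\!]$, with a coefficient field $K_0$ containing $L\overline{\mathbb{F}}_q$ through $p_1^*$. In this ring
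\[
\tilde y(w):=p_2^*w=\sigma(w)+\sigma(w')\varepsilon+\cdots\qquad(w\in L).
\]
Here $\sigma$ is an $\F(z)$-embedding, and it differs from the inclusion because $Z\neq\Delta$. We use the notation of Lemma~\ref{Lem:Zero2}, with $K$ an algebraic closure of $K_0$.

If the $x^{q^j},y^{q^j}$ are independent, then some $\Theta_{\mathbf{u}}$ has order zero. Otherwise, let $g_0\ne0$ be the constant term of $g$ and put
\[
\zeta:=g(\tilde y)-f(x)=g(\tilde y-y)=g_0\dot y\,\varepsilon+\cdots.
\]
An invertible matrix over $K$ transforms the rows $x^{q^j},\tilde y^{q^j}$ into $i+e$ rows which reduce to a basis of $N$, together with the rows $\zeta^{q^j}$ for $0\leq j<i-e$. Divide $\zeta^{q^j}$ by $\varepsilon^{q^j}$. By Lemma~\ref{Lem:Zero2}, the reductions of the resulting $2i$ rows are independent maps on $V$. So some $\Theta_{\mathbf{u}}$ has order exactly $\sum_{0\leq j<i-e}q^j$. Since $e\geq1$, the claim follows.

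A general $\overline{\mathbb{F}}_q$-linear combination $\Theta$ of the $\Theta_{\mathbf{u}}$ is non-zero and satisfies the bound of the claim for every $Z$. Write
\[
\mathcal{E}:=\operatorname{div}\Theta+p_1^*\mathcal{A}+p_2^*\mathcal{A}=\mu\Delta+\sum\mu_ZZ+\mathcal{E}',
\]
where $\mathcal{E}'$ is effective and has no component in $F$. Then $0\leq\mu_Z\leq\mu-q^{i-1}$, and $\mathcal{E}$ is numerically equivalent to $a(F_1+F_2)$. Since $\mathcal{E}'\cdot Z\geq0$ and $Z\cdot F\geq0$,
\[
\mathcal{E}'\cdot\Delta\leq\mathcal{E}'\cdot F\leq(\mathcal{E}-\mu\Delta)\cdot F=2n_0(a-\mu).
\]
On the other hand, $\Delta^2=2-2\mathfrak{g}$ and $\sum Z\cdot\Delta=2n_0+2\mathfrak{g}-2$. Hence
\[
\mathcal{E}'\cdot\Delta\geq2a+\mu(2\mathfrak{g}-2)-(\mu-q^{i-1})(2n_0+2\mathfrak{g}-2).
\]
Together these give $q^{i-1}(2n_0+2\mathfrak{g}-2)\leq2a(n_0-1)$. Now apply \eqref{Eq:Ratio}.
\end{proof}

\subsection{Linear relations among algebraic points}
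We first bound the dimension of a subspace of small height.

\begin{theorem}\label{Thm:Count}
Let $W\subset E(L)$ be a subspace.
\begin{enumerate}
\item If $\hh(W)<H_E\,q^{-r(\delta_L+14)}$, then $\dim W\leq r(\delta_L+14)+\log(1+\delta_L)$.
\item If $\hh(W)<H_E\,(q^{14r}n)^{-\iota}$, then $\dim W\leq2\log n+17r$.
\item If $\hh(W)<(q^{5r}n)^{-1}$, then $\dim W\leq\log n+\log(H_E+\log n)+11r$.
\end{enumerate}
\end{theorem}

\begin{proof}
In (1) and (2) we may assume that $\dim W>r$, and then that $W$ is normalized.

(1) Put $J:=\lceil\delta_L\rceil+5$. If Proposition~\ref{Prop:Lower} applied, then \eqref{Eq:gamma} would give
\[
q^{r(J+1)+2}\hh(W)\geq1+h_E/4\geq q^{-2}H_E.
\]
So $\hh(W)\geq H_Eq^{-r(\delta_L+7)-4}$, contrary to the hypothesis. Hence $\dim W<r(J+1)+\log(rJ)+4$. The assertion follows from $J<\delta_L+6$, $\log r\leq r-1$ and $\log J\leq3+\log(1+\delta_L)$.

(2) Put $J:=\lceil(\log n)/r\rceil+7$ and $i:=rJ$, so that $7\leq i<\log n+8r$. Suppose that $\dim W\geq2i+r$. Then Propositions~\ref{Prop:Lower} and~\ref{Prop:Upper} both apply. With $b$ as in \eqref{Eq:V}, we have $i+rb+5\leq\iota(\log n+14r)$. Therefore
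\[
q^{i+rb+5}\hh(W)<H_E\leq X:=h_E+J+2.
\]
Since $J-4\geq(J+2)/4$, Proposition~\ref{Prop:Lower} gives $\gamma\geq X/4-X/8=X/8$. Lemma~\ref{Lem:Local}(2) gives
\[
M_i(V)\leq q^{i+rb}\hh(W)+h_E+i+2\leq2rX.
\]
So $q^{i-1}\leq32rn$ by Proposition~\ref{Prop:Upper}. But $q^{i-1}\geq2^{7r-1}n\geq64rn$. This contradiction shows that $\dim W<2i+r<2\log n+17r$.

(3) We may assume $\dim W=5r+i$ with $i\geq1$. Choose a pole $v$ of $\theta$, so that $\epsilon_v\geq1/n$. Lemma~\ref{Lem:Local}(1) with $J=5$ gives a subspace $U\subset W$ of dimension $i$ on which $s_v\leq-1/n$. Then $M_{i,v}(U)\leq-q^{i-1}/n$. Using Lemma~\ref{Lem:Local}(2) at the other places, we get
\[
0\leq M_i(U)\leq-q^{i-1}/n+q^{i-5}/n+h_E+i+2.
\]
Hence $q^{i-2}\leq n(H_E+i+1)$. Put $X:=n(H_E+\log n)$. At the real value $i=\log X+6$, the left side is at least $16X$ and the right side is at most $9X$. The ratio of the left side to the right side increases with $i$. So $i<\log X+6$, which proves (3).
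\end{proof}

\begin{proof}[Proof of Theorems~\ref{Thm:Main} and~\ref{Thm:Degree}]
Each part of Theorem~\ref{Thm:Count} has the form: if $\hh(W)<\eta$, then $\dim W\leq\nu$. If $\rho=0$, then $\hh=0$, and Lemma~\ref{Lem:Reduction} gives $\deg G\leq\nu$. If $\rho\geq1$, then $\hh>0$. Take $c:=\lfloor\frac1r\log(\hh/\eta)\rfloor$ in Lemma~\ref{Lem:Reduction}. The resulting subspace has $\hh(W)<\eta$, and so
\[
\deg G\leq\nu+\rho c\leq\nu+\frac{\rho}{r}\log\frac{\hh}{\eta}.
\]
Parts (1), (2) and (3) give Theorem~\ref{Thm:Main}, \eqref{Eq:Deg1} and \eqref{Eq:Deg2}, respectively.
\end{proof}

\section{Applications and examples}

\subsection{A lower bound for the canonical height}
Our bounds do not require $\hh$ to be large, so they can also be read as lower bounds for heights.

\begin{corollary}\label{Cor:Height}
Every non-torsion point $P\in E(L)$ satisfies
\[
\hh(P)\geq\frac{H_E\cdot|E(L)_{\mathrm{tor}}|^{\,r}}{(q^{14r}n)^{2r+\iota}}.
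\]
\end{corollary}

\begin{proof}
Apply \eqref{Eq:Deg1} to $P$ together with an $\F$-basis of $E(L)_{\mathrm{tor}}$. Here $\rho=1$ and $\hh=\hh(P)$, and \eqref{Eq:Hilbert} gives $\deg G=\log|E(L)_{\mathrm{tor}}|$.
\end{proof}

For fixed $L$, the inequality $\hh(P)\gg h_E$ is the part of Ingram's analogue of Lang's conjecture \cite{Ing14} which concerns the $j$-invariant. The corollary gives it with polynomial dependence on the degree. Similarly, the case $\rho=0$ of \eqref{Eq:Deg1} bounds the torsion in terms of $q,r,n$, as conjectured in \cite{Poo97}.

\subsection{Optimality}
Let $u$ be a variable, and embed $\F[t]$ in $\F[u]$ by $t=u(u+1)^{r-1}$. Let $K:=\F(\vartheta)$, where $\vartheta(\vartheta+1)^{r-1}=\theta$. Then $K/k$ is separable of degree $r$, and its different has degree $2r-2$. So for $L/K$ finite and separable,
\begin{equation}\label{Eq:Tower}
r\delta_L=2r-2+\deg\Diff(L/K)/[L:K].
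\end{equation}
Let $C$ be the Carlitz $\F[u]$-module, given by $C_u=\vartheta+\tau$. Its restriction to $\F[t]$ is a Drinfeld module $E$ of rank $r$ over $K$. Since $C_u$ commutes with $\phi_t$, we have $\hh_v(x)=\lim_jq^{-j}\log^+|C_{u^j}(x)|_v$. In particular
\begin{equation}\label{Eq:Carlitz}
\hh_v(C_u(x))=q\,\hh_v(x),\qquad\hh_v(x)\leq\log\max\{1,|x|_v,|\vartheta|_v\}.
\end{equation}
We recall from \cite[Ch.~12]{Ros02} that $K(C[\mathfrak{a}])/K$ is tamely ramified at infinity and unramified at the finite primes not dividing $\mathfrak{a}$. If $\mathfrak{a}$ is squarefree, the ramification index at $\mathfrak{p}\mid\mathfrak{a}$ is $q^{\deg\mathfrak{p}}-1$.

Let $\alpha_1,\dots,\alpha_\rho$ be an $\F$-basis of $\mathbb{F}:=\mathbb{F}_{q^\rho}$, with $\mathbb{F}:=\F$ if $\rho=0$. Put $Q_j:=\alpha_j/(\vartheta-1)$. For $a\neq0$ in $\F[u]$, the point $C_a(Q_j)$ has a pole of order $q^{\deg a}$ at $\vartheta=1$, with leading coefficient in $\F^\times\alpha_j^{q^{\deg a}}$. So the $Q_j$ are linearly independent over $\F[u]$.

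The next lemma bounds a different by splitting the extension over a small disc, in the spirit of \cite{AS02}.

\begin{lemma}\label{Lem:Kummer}
For $e\geq1$, let $L$ be the splitting field over $\mathbb{F}K$ of the polynomials $C_{u^e}(X)-Q$ with $Q\in\{0,Q_1,\dots,Q_\rho\}$. Then $\delta_L\leq e/r+4$.
\end{lemma}

\begin{proof}
These polynomials are monic with derivative $\vartheta^e$. So $L/K$ is separable and unramified outside $\vartheta=0,1,\infty$. By successive approximation, every element of $\mathbb{F}[\![1/\vartheta]\!]$ has a preimage under $C_u$ in the same ring. Hence the ramification at infinity is that of $K(C[u^e])$. It is tame, and contributes at most $1$ to the last term of \eqref{Eq:Tower}.

Let $(\pi,m)$ be $(\vartheta,e+1)$ or $(\vartheta-1,2)$. Let $w$ be a place of $L$ above $\pi$, with completed valuation ring $\mathcal{O}_w$. We show that the different at $w$ divides $\pi^m$. Then \eqref{Eq:Tower} gives $r\delta_L\leq e+2r+2$, which proves the lemma.

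Put $\mathcal{T}:=\mathcal{O}_w[\![T]\!]$. By separability, $\vartheta\mapsto\vartheta+\pi^mT$ extends to an $\mathbb{F}$-embedding
\[
L\to L_w[\![T]\!],\qquad x\mapsto\tilde x=x+\pi^m\frac{dx}{d\vartheta}T+\cdots.
\]
Let $\tilde C_u:=\tilde\vartheta+\tau$. Let $R$ be a root of $C_{u^e}(X)-Q$, and put $S:=\tilde Q-\tilde C_{u^e}(R)$.

If $\pi=\vartheta$, then $Q$ and $R$ are integral and $S\in\pi^{e+1}T\mathcal{T}$. By $T$-adic approximation, $\tilde C_u$ maps $\pi^aT\mathcal{T}$ onto $\pi^{a+1}T\mathcal{T}$ for all $a\geq1$. If $\pi=\vartheta-1$, then $\tilde Q-Q\in T\mathcal{T}$ and $\pi R^{q^j}\in\mathcal{O}_w$ for $j\leq e$, so $S\in T\mathcal{T}$. In this case $\tilde C_u$ maps $T\mathcal{T}$ onto itself.

In both cases $\tilde C_{u^e}(X)=\tilde Q$ has a root in $R+T\mathcal{T}$. By uniqueness in Hensel's lemma, this root is $\tilde R$. Hence the embedding takes $L$ into the fraction field of $\mathcal{T}$. Choose a uniformizer $\varpi\in L$ at $w$ which is integral over $\F[\vartheta]$. Since $\mathcal{T}$ is integrally closed, $\tilde\varpi\in\mathcal{T}$. Thus $\pi^m\,d\varpi/d\vartheta\in\mathcal{O}_w$, as required.
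\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Optimal}]
(1) Take $L$ as in Lemma~\ref{Lem:Kummer}. Let $\lambda$ generate $C[u^e]$ over $\F[u]$. Its annihilator in $\F[t]$ is $(t^e)$. Theorem~\ref{Thm:Main}, applied to $\lambda$, shows that $\delta_L\to\infty$ as $e\to\infty$.

If $\rho=0$, take the single point $\lambda$. Then $\deg G=e\geq r(\delta_L-4)$. We note that here $n\leq rq^e$, so also $\deg G\geq\log n-\log r$.

If $\rho\geq1$, choose $R_j\in L$ with $C_{u^e}(R_j)=Q_j$. For any $b\geq1$, consider the $\rho+1$ points
\[
P_0:=R_1,\qquad P_j:=\phi_{t^b}(R_j)-R_{j+1}\quad(1\leq j<\rho),\qquad P_\rho:=\phi_{t^b}(R_\rho)+\lambda.
\]
The $R_j$ are independent. So $(a_0,\dots,a_\rho)$ is a relation exactly when $a_0=-t^ba_1$, $a_j=t^ba_{j+1}$ for $1\leq j<\rho$, and $t^e\mid a_\rho$. Hence $G$ has a single generator, of degree $\rho b+e$.

By \eqref{Eq:Carlitz}, $\hh(\{Q_1,\dots,Q_\rho\})\leq2/r$, and so $\hh\leq q^{rb-e+1}$. Since $H_E\geq1$, we obtain
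\[
\frac{\rho}{r}\log\frac{\hh}{H_E}+(\rho+r)(\delta_L-5)\leq\frac{\rho}{r}(rb-e+1)+(\rho+r)\Big(\frac er-1\Big)\leq\rho b+e.
\]
Finally, $\hh\geq\hh(P_\rho)=q^{rb}\hh(R_\rho)$ tends to infinity with $b$.

(2) Let $\mathfrak{a}$ be the product of the monic primes of $\F[u]$ of degree at most $y$, where $y\geq1$. Take $L:=K(C[\mathfrak{a}])$, and let the $P_i$ be an $\F$-basis of $C[\mathfrak{a}]$. By \eqref{Eq:Hilbert}, $\deg G=\deg\mathfrak{a}\leq2q^y$. The identity $\sum_{\deg\mathfrak{p}\mid j}\deg\mathfrak{p}=q^j$ gives
\[
\sum_{\mathfrak{p}\mid\mathfrak{a}}\frac{\deg\mathfrak{p}}{q^{\deg\mathfrak{p}}-1}\geq\sum_{j=1}^yq^{-j}\sum_{\deg\mathfrak{p}\mid j}\deg\mathfrak{p}=y.
\]
All ramification in $L/K$ is tame, so \eqref{Eq:Tower} gives $r\delta_L\leq\deg\mathfrak{a}-y+2r-1$. In particular $1+\delta_L\leq3+2q^y\leq q^{y+2}$. Therefore
\[
\deg G\geq r\delta_L+y-2r+1\geq r(\delta_L-3)+\log(1+\delta_L).
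\]
By Theorem~\ref{Thm:Main}, $\delta_L\to\infty$ as $y\to\infty$.
\end{proof}

\end{document}
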